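\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\V}{\mathbb V}\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}\newcommand{\fd}{\mathfrak d}\newcommand{\fB}{\mathfrak B}
\newcommand{\uu}{\mathbf u}\newcommand{\dR}{\mathrm{dR}}\newcommand{\Qb}{\overline{\Q}_p}
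\DeclareMathOperator{\per}{per}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{On a local Zilber--Pink theorem for $p$-adic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\V$ be a de Rham local system on a curve over a $p$-adic field, whose period map has Zariski closure of dimension $N$. We prove that, on any quasi-compact open set, the points whose $p$-adic period has transcendence degree at most $N-2$ are all defined over a single finite extension of $\Q_p$. Nothing is assumed about $p$, the reduction, or the ramification of the points. Over a base of higher dimension we bound the different of the corresponding points and show that their reductions are not Zariski dense.

It follows that the unlikely intersections on a complete curve with full monodromy in a Shimura variety have bounded local degree at every prime. It also follows that, in a one-parameter family of abelian varieties of dimension at least two with full monodromy, the Fontaine integral is injective at all points of large degree in any quasi-compact open set.
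\end{abstract}
\maketitle

\section{\bf Introduction}

Iovita, Morrow and Zaharescu \cite{IMZ} showed that the Fontaine integral $\varphi_A\colon T_p(A)\to\Lie(A)\otimes\C_p(1)$ of \cite{Fon}, when it is injective, uniformizes an abelian variety with good reduction much as the period lattice does over $\C$. Injectivity fails when the $p$-adic periods satisfy extra relations. In this article we ask how often this happens in a family, and more generally how often the periods satisfy extra relations of any kind.

\subsubsection*{The complex picture}
Consider a variation of Hodge structure on a curve, whose period map has Zariski closure of dimension $N$. There may be many points whose Mumford--Tate domain has dimension $N-1$. The Zilber--Pink conjecture predicts that only finitely many have a Mumford--Tate domain of dimension at most $N-2$.

\subsubsection*{The $p$-adic picture}
Let $K/\Q_p$ be finite and let $X$ be a smooth, geometrically connected $K$-variety of dimension $d\geq1$. Let $\V$ be a de Rham $\Z_p$-local system of rank $r$ on $X$, and let $(V,\nabla,\Fil)$ be the associated algebraic filtered bundle with connection \cite{Sch,LZ,DLLZ}. The cohomology of any smooth proper family is an example. Let $N$ be the dimension of the Zariski closure of the formal period map at a point of $X$.

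For $x\in X(\overline K)$, the isomorphism $\V_x\otimes B_\dR\cong V_x\otimes B_\dR$ turns the Hodge filtration into a $B_\dR$-point $\per(x)$ of the flag variety of $\V_x[1/p]$. Put
\[
\delta(x):=\operatorname{trdeg}_{\Q_p}\Q_p(\per(x)).
\]
For an abelian variety, $\per(x)$ is given by the integrals of holomorphic differentials of \cite{Cz}, which lift the Fontaine integral to $B_\dR^+$. The number $\delta(x)$ is the local counterpart of the dimension of the Mumford--Tate domain; see the proof of Lemma \ref{lem:Z}.

\subsection{Main contributions}

\begin{thmx}\label{thm:A}
Suppose that $X$ is a curve, and let $U\subset X^{\rm an}$ be a quasi-compact open set. There is a finite extension $L/K$ such that every $x\in U(\overline K)$ with $\delta(x)\leq N-2$ belongs to $X(L)$.
\end{thmx}

In higher dimension, we say that $\V$ is \emph{simple} if $(X,V,\nabla,\Fil)$ descends to a finitely generated field $K_0$ and, for some embedding $K_0\subset\C$, underlies a polarized integral variation of Hodge structure with generically immersive period map and almost $\Q$-simple connected algebraic monodromy group.

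\begin{thmx}\label{thm:B}
Suppose that $\V$ is simple, and let $\mathcal E$ be the set of $x\in X(\overline K)$ with $\delta(x)<N-d$.
\begin{enumerate}
\item There is a dense Zariski open $X^\circ\subset X$ such that, for every quasi-compact open $U\subset X^{\circ,\rm an}$, the valuation of the different of $K(x)/K$ is bounded for $x\in\mathcal E\cap U$.
\item For every flat model $\mathcal X$ of $X$ of finite type over $\cO_K$, the reductions of the points of $\mathcal E\cap\mathcal X(\cO_{\overline K})$ lie in a closed subset of dimension less than $d$.
\end{enumerate}
\end{thmx}

Part (1) is an inequality of Schanuel type: $\delta(x)\geq N-d$ as soon as $x\in U$ is sufficiently wildly ramified. Theorem \ref{thm:A} has the following two consequences.

\begin{corx}\label{cor:C}
Let $X$ be a smooth, geometrically connected curve over a number field $F$. Let $X\to S$ be a morphism to a Shimura variety of neat level, whose image lies in no weakly special subvariety of positive codimension. Let $\mathcal E$ be the set of points of $X(\overline F)$ mapping into special subvarieties of codimension at least two, and let $\mathfrak p$ be a finite place of $F$. Then the points of $\mathcal E$ in any quasi-compact open subset of $X_{F_{\mathfrak p}}^{\rm an}$ have bounded degree over $F_{\mathfrak p}$. In particular, if $X$ is complete, then $F(\mathcal E)$ has finite local degree at every finite place.
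\end{corx}

\begin{corx}\label{cor:D}
Let $A\to X$ be an abelian scheme of relative dimension $g\geq2$ over a curve over $K$, with geometric monodromy Zariski dense in $\mathrm{Sp}_{2g}$. Let $U\subset X^{\rm an}$ be a quasi-compact open set. There is a finite extension $L/K$ such that $\varphi_{A_x}$ is injective for all $x\in U(\overline K)\setminus X(L)$.
\end{corx}

\begin{remark}
Theorem \ref{thm:A} is optimal in two ways. Take the Kummer local system on a curve in $\mathbb G_m^n$ which lies in no proper coset. Then $N=n$, and if the coordinates $x_i$ are units, $\delta(x)$ is the dimension of the $\Q_p$-span of the $\log x_i$. For $n=1$, roots of unity show that $N-2$ cannot be replaced by $N-1$. For $n=3$, every point with coordinates in $\Z_p^\times$ has $\delta(x)\leq N-2$, so bounded degree cannot be replaced by finiteness.
\end{remark}

\begin{remark}
We do not prove the global Zilber--Pink conjecture. We also do not bound the degree when $d>1$, or treat points approaching the boundary of $X$. Our bounds are not effective.
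\end{remark}

\subsection{Related results}
The uniformization of \cite{IMZ} was extended to $p$-divisible groups in \cite{HMW} and to abeloid varieties in \cite{NSZ}. These works concern one variety at a time. Howe and Klevdal \cite{HK2,HK3} study the transcendence of period points, mainly on local Shimura varieties, and find that the usual conjectures on unlikely intersections do not transfer directly to that setting. See \cite{Ser} for results on formal groups.

The model for our theorems is Coleman's control of the ramification of torsion points on curves \cite{Col}, recently completed by Minamide \cite{Min}. The closest work known to us is that of Dogra and Pandit \cite{DP}, who extend the methods of Coleman and Buium to unlikely intersections on certain curves in abelian varieties. For Shimura varieties, the Zilber--Pink conjecture is known for curves under various extra hypotheses, through height bounds and point counting; see \cite{HP} and the survey \cite{Daw}. We use neither tool.

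The view of algebraic numbers as functions on an infinitesimal neighbourhood in $B_\dR^+$ comes from Fontaine, Colmez and \cite{IZ}, and the deformation of untilts from \cite{FF}. Convergent subrings of $B_\dR^+$ like ours occur in work of Fontaine and of Wiersig. The last step of Section \ref{sec:limits} is the familiar non-splitting of the Faltings extension; cf.\ \cite{Hyo}. Proposition \ref{prop:Delta} is a standard argument of geometric Zilber--Pink type; cf.\ \cite{BKU}.

\subsection{Organization of paper}
In Section \ref{sec:periods} we state a general theorem and prove that the de Rham comparison converges uniformly. In Section \ref{sec:ball} we show that an unlikely point has few nearby conjugates. Section \ref{sec:different} contains the main idea. If the different is large, a very small change of untilt moves the point a fixed distance, and at that scale the equations satisfied by its periods vary in an \emph{algebraic} one-parameter family. Section \ref{sec:limits} treats points with bounded different. In Section \ref{sec:applications} we deduce the results above.

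\subsection{Conventions}
The prime $p$ is arbitrary and $v(p)=1$. We write $C=\C_p$, with residue field $k$, and $\fd(L)$ for the valuation of the different of $L/\Q_p$. In Sections \ref{sec:periods}--\ref{sec:limits} we regard $X$ as a variety over $\Q_p$. We put $A=W(\cO_C^\flat)$ and $B^+=B_\dR^+$ there, and $\xi$ is a generator of the kernel of $\theta\colon A\to\cO_C$.

We fix a non-principal ultrafilter on $\mathbb N$. Limits and the words ``almost all'' refer to it. The ring of bounded sequences in $C$, modulo those tending to zero, is a complete algebraically closed field $\Omega$. A sequence of $C$-points $x_n$ of an affinoid $U$ has a limit $x_\infty\in U(\Omega)$.

\section{\bf Periods of de Rham local systems}\label{sec:periods}

\subsection{Unlikely points}
An \emph{arc} over a field $\F\supset\Q_p$ is a morphism $a\colon\operatorname{Spec}\F[[z]]\to X$. In a horizontal basis of $a^*V$, the filtration is an $\F[[z]]$-point $\per(a)$ of a flag variety $\cF$ of $\GL_r$. Let $\delta(a)$ be its transcendence degree over $\F$.

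\begin{definition}
Let $\Delta$ be the minimum of $\delta(a)-1$ over all non-constant arcs over all fields. A point $x\in X(\Qb)$ is \emph{unlikely} if $\delta(x)<\Delta$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $U\subset X^{\rm an}$ be a quasi-compact open set.
\begin{enumerate}
\item The number $\fd(\Q_p(x))$ is bounded on the unlikely points of $U$.
\item If $d=1$, the unlikely points of $U$ have bounded degree.
\item The reductions of the integral unlikely points on any flat model of $X$ of finite type lie in a closed subset of dimension less than $d$.
\end{enumerate}
\end{theorem}

We may assume $\Delta\geq1$. Fix a $\GL_r$-equivariant embedding $\cF\subset\PP(\Lambda)$ over $\Z$ and a basis of $\Lambda$. A \emph{form} is a homogeneous polynomial on $\Lambda$. The letter $I$ always denotes a set of $\Delta+1$ of the coordinates. If for each $I$ we are given a non-zero form in the variables $I$, then their common zero locus has dimension less than $\Delta$.

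\subsection{Local monodromy}
Let $\fh$ be a subspace of $\mathfrak{gl}_r$ over a field of characteristic zero. Over an algebraic closure, consider the semisimple $\Theta\in\fh$ with integer eigenvalues whose associated filtration has the type of $\Fil$ and satisfies $\dim\fh/\Fil^0\fh<\Delta$. Let $Z(\fh)\subset\cF$ be the Zariski closure of the set of these filtrations. Its formation commutes with extension of the field.

For $x\in X(\Qb)$, let $H_x$ be the identity component of the Zariski closure of the Galois image in $\GL(\V_x[1/p])$. Put $\fh_x=\Lie H_x$ and $\fh_x^\dR=D_\dR(\fh_x)\subset\End(V_x)$.

\begin{lemma}\label{lem:Z}
If $x$ is unlikely, then $\per(x)\in Z(\fh_x)$ and $\Fil_x\in Z(\fh_x^\dR)$. Moreover, there is an integer $D$, independent of $x$, at which the Hilbert function of these two varieties is smaller than the number $\binom{D+\Delta}{\Delta}$ of monomials of degree $D$ in the variables $I$.
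\end{lemma}

\begin{proof}
Pass to a finite extension over which the Galois image is dense in $H_x$. The Hodge filtration is an exact tensor filtration of the fibre functor $D_\dR$ on $\operatorname{Rep}H_x$. Hence it is split by some $\Theta\in\fh_x^\dR\otimes\Qb$ \cite[IV.2.4]{Saa}.

The Galois action on $\per(x)$ is given by the inverse of the action on $\V_x$. So the $\Q_p$-Zariski closure of $\per(x)$ is stable under $H_x$. It therefore contains the orbit of $\per(x)$, which has dimension $\dim\fh^\dR_x/\Fil^0$. This number is thus at most $\delta(x)<\Delta$, which gives $\Fil_x\in Z(\fh_x^\dR)$. The comparison isomorphism gives $\per(x)\in Z(\fh_x)$.

Every $\Theta$ in the definition of $Z(\fh_x)$ is $H_x$-conjugate into the Lie algebra of a fixed maximal torus, which contains only finitely many such elements. Hence $\dim Z(\fh_x)<\Delta$. (The same argument shows that $\delta(x)=\dim\fh_x^\dR/\Fil^0$ for every $x$.) The sets whose closures are the $Z(\fh)$ form a constructible family over a union of Grassmannians, so the $Z(\fh)$ have bounded degree. The Hilbert functions in question are therefore uniformly $O(D^{\Delta-1})$.
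\end{proof}

\subsection{Charts}
Covering $U$ by finitely many affinoids, we may assume the following. The variety $X$ is affine, with \'etale coordinates $T=(T_1,\dots,T_d)$. The set $U$ is affinoid, and $T$ maps it to the unit torus by a composite of rational embeddings and finite \'etale maps. The bundle $V$ has a basis in which $\Fil$ is the standard flag $[e_0]\in\PP(\Lambda)$.

Choose a finitely generated $\Z_p$-algebra $\cO\subset\cO(X)$, containing the $T_i$ and bounded by $1$ on $U$, with $\cO[1/p]=\cO(X)$. Let $\uu=(\uu_1,\dots,\uu_d)$ be the variables of Taylor expansion in $T$. Let $Y(\uu)\in\GL_r(\cO(X)[[\uu]])$ be the fundamental solution of $\nabla$ with $Y(0)=1$, and put
\[
y(\uu)=Y(\uu)^{-1}e_0.
\]
Since $\partial/\partial T_i$ and $\nabla$ have bounded denominators, there is an integer $c$ such that the coefficient of $\uu^\nu$ in $Y^{\pm1}$, in $y$, and in the Taylor series of any element of $\cO$, has entries in $p^{-c|\nu|}\cO$.

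For $x\in U(C)$ and $\rho\leq p^{-c-1}$, Taylor expansion identifies the closed polydisc of radius $\rho$ with a ball $\fB(x,\rho)\subset X_C^{\rm an}$. The connection is trivial on this ball. The specialization $y_x(\uu)$ represents the Hodge filtration transported to $x$.

\subsection{The comparison isomorphism}
Let $\widetilde U\to U$ be the pro-finite \'etale torsor obtained by extending scalars to $\Qb$, extracting all $p$-power roots of the $T_i$, and trivializing $\V$. It is affinoid perfectoid; let $R$ be its ring. By \cite[Proposition 6.10]{Sch}, we have $\cO\mathbb B_\dR^+(\widetilde U)=B^+(R)[[\uu]]$ with $\uu_i=T_i-[T_i^\flat]$. Setting $\uu=0$ gives a map $\iota\colon\cO(X)\to B^+(R)$, through which we view $Y$ and $y$ as series over $B^+(R)$. The comparison isomorphism is horizontal, so its matrix is
\[
Y(\uu)\,g,\qquad g\in\GL_r(B^+(R)[1/\xi]).
\]

Let $\eta$ be a point of $U$ with values in a complete algebraically closed field $C'$. A \emph{lift} of $\eta$ is a $\Q_p$-algebra map $\hat\eta\colon\cO(X)\to B^+(C')$ with $\theta\circ\hat\eta=\eta$. Choose $\tilde\eta\colon R\to C'$ above $\eta$, and substitute $u(\hat\eta)=\hat\eta(T)-[T^\flat]$ for $\uu$. The resulting matrix is functorial in $C'$, and changing $\tilde\eta$ multiplies it on the right by an element of $\GL_r(\Z_p)$. Put
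\[
\per(\hat\eta)=[\,g^{-1}y(u(\hat\eta))\,].
\]
If $\eta$ is defined over a complete discretely valued field $M$ with perfect residue field, then $M\subset B^+(C')$ gives a canonical lift. In that case the matrix is Fontaine's comparison matrix for $\V_\eta$.

\subsection{Convergence}
For $m\geq0$, let $A_m\subset B^+$ be the ring of sums $\sum_j a_j(\xi/p^m)^j$ with $a_j\in A$. It does not depend on $\xi$, and $A_m\cap\ker\theta=(\xi/p^m)A_m$. Define $A_m(C')$ and $A_m(R)$ in the same way, using power-bounded elements.

More generally, let $A'\subset B^+$ be a subring on which $\ker\theta$ is generated by a uniformizer $\xi'$ of $B^+$, and let $b\in A'$ have $\theta(b)\neq0$. For $a_j\in A'$, induction on $j$ shows that
\begin{equation}\label{eq:tel}
\sum_ja_j(\xi'/b)^j=0\iff a_j=\xi'c_j-bc_{j-1}\ \text{ for some }c_j\in A'\text{ with }c_{-1}=0.
\end{equation}

\begin{lemma}\label{lem:hensel}
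Let $L$ be a complete discretely valued extension of $\Q_p$ with perfect residue field $l$, whose different over $W(l)$ has valuation at most the integer $e$. Then $\cO_L\subset A_{2e}(\widehat{\overline L})$.
\end{lemma}

\begin{proof}
Let $E$ be the Eisenstein polynomial of a uniformizer $\pi$. Then $E([\pi^\flat])$ is a multiple of $\xi=p^{2e}(\xi/p^{2e})$, while $E'([\pi^\flat])$ divides $p^e$ in $A_{2e}$. Newton's method converges $(\xi/p^{2e})$-adically from $[\pi^\flat]$ to $\pi$.
\end{proof}

\begin{prop}\label{prop:conv}
There are integers $m_0$ and $h$ such that $\iota(\cO)\subset A_{m_0}(R)$, and such that the endomorphisms $G=(p\xi)^hg$ and $G'=(p\xi)^hg^{-1}$ of $\Lambda$ have entries in $A_{m_0}(R)$.
\end{prop}

\begin{proof}
Let $\eta$ be one of the finitely many Shilov points of $U$. Embed its discretely valued residue field in a complete discretely valued field $M$ with perfect residue field, and put $C'=\widehat{\overline M}$. The canonical lift $\hat\eta$ shows that $\V_\eta$ is a de Rham representation of the Galois group of $M$. So it becomes semistable over a finite extension $M'$ \cite{Ber}.

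For large $m$, the ring $A_m(C')$ contains $A_{\rm cris}$, $\log([p^\flat]/p)$ and $\cO_{M'}$, and $t/\xi$ is a unit in $A_m(C')[1/p]$. Hence the comparison matrix and its inverse have entries in $(p\xi)^{-h}A_m(C')$, with $m$ and $h$ independent of $\tilde\eta$.

We also have $\hat\eta(\cO)\subset A_m(C')$, and the entries of $u(\hat\eta)$ lie in $p^c(\xi/p^{m+c})A_{m+c}(C')$. Taylor expansion from $\hat\eta$ shows that, at $\tilde\eta$, the ring $\iota(\cO)$ lies in $A_{m+c}(C')$. The same is then true of the entries of $Y(u(\hat\eta))^{\pm1}$. Thus the assertion holds at all $\tilde\eta$ above all Shilov points, with the same constants.

These points compute the norm of $R$. So if $b\in B^+(R)$ lies in $A_{m_0}$ at all of them, then $\theta(b)$ is power-bounded. We may then write $b=a+(\xi/p^{m_0})b'$ with $a\in W(R^{\circ\flat})$, and $b'$ has the same property as $b$. Iterating gives $b\in A_{m_0}(R)$.
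\end{proof}

\section{\bf Conjugates of an unlikely point in a small ball}\label{sec:ball}

From now on $x_n\in U(\Qb)$ is a sequence of unlikely points, with limit $x_\infty$. We choose $C$-linear maps $\tilde x_n\colon R\to C$ above them, and write $G_n,G_n'$ for the values of $G,G'$.

\begin{lemma}\label{lem:isolated}
Let $P_1,\dots,P_l$ be forms over $\Omega$ whose zero locus has dimension at most $\Delta$. Write $P_i=\lim P_{n,i}$ with forms $P_{n,i}$ over $C$. There are $\rho>0$ and $M$ with the following properties.
\begin{enumerate}
\item The series $P_i(y_{x_\infty}(\uu))$ have no common zero with $0<|\uu|\leq\rho$ in any complete extension of $\Omega$.
\item For almost all $n$, the series $P_{n,i}(y_{x_n}(\uu))$ have at most $M$ common zeros with $|\uu|\leq\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The series $f_i=P_i(y_{x_\infty}(\uu))$ generate an ideal of $\Omega[[\uu]]$ containing a power of the maximal ideal. Otherwise their zero locus would contain a non-constant arc $a$, and $\delta(a)\leq\Delta$ would contradict the definition of $\Delta$.

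So for some $q$ and all $|\nu|=q$, there are polynomials $h_{\nu,i}$ such that $\uu^\nu-\sum_ih_{\nu,i}f_i$ vanishes to order greater than $q$. At a small common zero this gives $|\uu|^q=O(|\uu|^{q+1})$, which proves (1).

For small $\rho$, these remainders have norm less than $\rho^q/p$ on the polydisc of radius $\rho$. After lifting the $h_{\nu,i}$, the same holds for almost all $n$. By successive approximation, the quotient of the Tate algebra by the $P_{n,i}(y_{x_n})$ is spanned by the monomials of degree less than $q$. This proves (2).
\end{proof}

We use the main theorem of Shimizu \cite{Shi} in the following form. Suppose that a de Rham local system on $\operatorname{Sp}L\langle S_1^{\pm1},\dots,S_d^{\pm1}\rangle$ has a connection with a basis of horizontal sections. Then it becomes horizontal semistable after a finite extension of $L$. In particular, the horizontal sections are then $D_0\otimes_{L_0}L$ for a Frobenius module $D_0$ over the maximal unramified subfield $L_0$, and $D_0$ specializes to $D_{\rm st}$ at every classical point.

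\begin{prop}\label{prop:few}
\begin{enumerate}
\item There are $\rho_1>0$ and $M$ such that, for almost all $n$, at most $M$ conjugates $x'$ of $x_n$ under wild inertia satisfy $|T(x')-T(x_n)|\leq\rho_1$.
\item If $x_\infty\in U(C)$, then almost all $x_n$ have degree below a fixed bound.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:Z}, for each $I$ there is a form of degree $D$ and norm one in the variables $I$ vanishing on $Z(\fh^\dR_{x_n})$. Apply Lemma \ref{lem:isolated} to the limits of these forms. We find $\rho_1\leq p^{-c-2}$ such that, for almost all $n$, boundedly many points of $\fB(x_n,\rho_1)$ have transported Hodge filtration in $Z(\fh^\dR_{x_n})$.

The ball $\fB=\fB(x_n,p^{-c-2})$ lies in a product of circles inside $\fB(x_n,p^{-c-1})$. By Shimizu's theorem, parallel transport identifies all the spaces $D_{\rm pst}(\V_x)$, for $x\in\fB(\Qb)$, with one Frobenius module $D_\fB=D_0\otimes\Q_p^{\rm ur}$. The stabilizer of $\fB$ in $\operatorname{Gal}(\Qb/\Q_p)$ acts on $D_\fB$ by transport of structure.

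Suppose that $\sigma$ preserves $\fB(x_n,\rho_1)$ and the subspace $\fh=D_{\rm pst}(\fh_{x_n})$ of $\End(D_\fB)$. Then $D_{\rm pst}(\fh_{\sigma x_n})=\fh$. By Lemma \ref{lem:Z}, $\sigma x_n$ is one of the boundedly many points above.

(1) The elements of wild inertia preserving $\fB$ act on $D_\fB$ through a finite $p$-group. Its traces are unramified sums of $p$-power roots of unity, hence rational. By Schur's theorem its order is bounded in terms of $r$. So $\fB(x_n,\rho_1)$ contains boundedly many wild conjugates of $x_n$, and the same holds for each wild conjugate of this ball. For $x'$ as in (1), the ball $\fB(x',\rho_1)$ meets the fibre $T^{-1}(T(x_n))$, which has bounded size.

(2) Here $\fB$ and $\fB(x_n,\rho_1)$ are the same for almost all $n$. Let $\Phi$ be the $L_0$-linear power of Frobenius on $\End(D_0)$. Since $\fh$ is stable under Frobenius, the arithmetic Frobenius over $L_0$ moves $\fh$ as $\Phi^{-1}$ does. Since $\fh$ is defined over a finite extension, some power of $\Phi$ preserves it. Hence so does the identity component of the Zariski closure of $\Phi^\Z$. Thus one open subgroup of the Galois group, independent of $n$, preserves both $\fh$ and $\fB(x_n,\rho_1)$. The orbit of $x_n$ under this subgroup has bounded size.
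\end{proof}

\section{\bf The bound on the different}\label{sec:different}

In this section we prove Theorem \ref{thm:main}(1). Put $L_n=\Q_p(x_n)$, and suppose that $\fd_n=\fd(L_n)\to\infty$. Let $\pi_n$ be a uniformizer of $L_n$ and $E_n$ its Eisenstein polynomial over the maximal unramified subfield $L_{n,0}$. Then $E_n([\pi_n^\flat])$ generates $\ker\theta$. With $M$ as in Proposition \ref{prop:few}(1), put
\[
m_n=\lfloor\fd_n\rfloor-2M-1,\qquad \lambda_n=E_n([\pi_n^\flat])/p^{m_n}.
\]

\subsection{An algebraic family of equations}
Choose a section $s\colon C\to A[1/p]$ of $\theta$ with $s(0)=0$, with $s(z)=[z^\flat]$ for $0\leq v(z)<1$, and with $s(pz)=ps(z)$. Every $b\in B^+$ is uniquely a sum $\sum_js(z_j)\lambda_n^j$. Subtracting one term at a time shows that $b\in p^eA_{m_n}$ if and only if $v(z_j)\geq e$ for all $j$.

The \emph{symbol} of a sequence $b_n=\sum_js(z_{n,j})\lambda_n^j\in A_{m_n}$ is $\sum_j(\lim z_{n,j})\lambda^j\in\Omega[[\lambda]]$. The sequence is \emph{negligible} if for every $l$ we have $b_n\in p^{lm_n}A_{m_n}$ for almost all $n$.

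\begin{lemma}\label{lem:symbol}
For every $I$ there are forms $P_{n,I}$ of degree $D$ in the variables $I$, with coefficients in $A_{m_n}$, such that:
\begin{enumerate}
\item their symbol $P_I(\lambda;\cdot)$ is non-zero and has coefficients in $\Omega[\lambda]$;
\item $P_{n,I}\circ G_n$ is the sum of a form with negligible coefficients and a form vanishing on $Z(\fh_{x_n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The forms of degree $D$ over $\Z_p$, modulo those vanishing on $Z(\fh_{x_n})$, form a free module. By Lemma \ref{lem:Z} its rank is smaller than the number of monomials in the variables $I$.

Asking that the class of $P\circ G_n$ vanish is therefore a homogeneous linear system in the coefficients of $P$, with more unknowns than equations. By Proposition \ref{prop:conv}, this system has coefficients in $\prod_nA_{m_0}$. Such a system has a non-zero solution over any non-zero commutative ring. Apply this to the quotient of $\prod_nA_{m_0}$ by the ideal of negligible sequences. We get forms $P_n$ over $A_{m_0}$ which satisfy (2) and are not negligible.

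Let $e_n$ be the largest integer such that $P_{n,I}=p^{-e_n}P_n$ has coefficients in $A_{m_n}$. For some $l$ we have $e_n\leq lm_n$ for almost all $n$, so (2) persists. Since $P_n$ has coefficients in $A_{m_0}$, the expansions of the coefficients of $P_{n,I}$ satisfy
\[
v(z_{n,j})\geq j(m_n-m_0)-lm_n.
\]
The right side tends to infinity uniformly for $j>l$, so the symbol is a polynomial. By the maximality of $e_n$, some $z_{n,j}$ has valuation less than $1$. Necessarily $j\leq l$ for almost all $n$, so the symbol is non-zero.
\end{proof}

Let $\Sigma\subset\Omega$ be the finite set of $\beta$ for which some $P_I(\beta;\cdot)$ is the zero form. The common zero locus of the $P_I$ in $(\mathbb A^1\setminus\Sigma)\times\PP(\Lambda)$ has fibres of dimension less than $\Delta$ over $\mathbb A^1\setminus\Sigma$. So the closure $W$ of its image in $\PP(\Lambda)$ has dimension at most $\Delta$.

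Fix $\rho\in p^\Z$ with $\rho\leq\min(\rho_1,p^{-c-1})$, small enough that Lemma \ref{lem:isolated}(1) holds for equations of $W$. We shall contradict that statement.

\subsection{Moving the untilt}
In this subsection $n$ is large and we drop it from the notation.

\begin{lemma}\label{lem:roots}
Every root $\pi'\neq\pi$ of $E$ satisfies $v(\pi'-\pi)\leq2$.
\end{lemma}

\begin{proof}
Write $E=\sum_{i\leq e}a_iZ^i$. The coefficient of $Z^j$ in $E(\pi+\pi Z)$ is $c_j=\sum_i\binom ija_i\pi^i$. For $j\geq1$, the non-zero terms of this sum have distinct valuations. Since $j\binom ij=i\binom{i-1}{j-1}$, we get $v(c_j)\geq v(c_1)-v(j)\geq v(c_1)-(j-1)$. Hence every non-zero root of $E(\pi+\pi Z)$ has valuation at most $1$.
\end{proof}

Write $T(x)=F(\pi)$ with $F\in\cO_{L_0}[Z]^d$. Let $\|\cdot\|_\kappa$ be the supremum norm on the disc $|Z-\pi|\leq\kappa$.

Suppose that $\kappa<|\pi|$ and $\|F-F(\pi)\|_\kappa\leq\rho$. The roots of $E$ in this disc are conjugates of $\pi$ under wild inertia. They give distinct conjugates of $x$, because $L=\Q_p(x)$. By Proposition \ref{prop:few}(1) there are at most $M$ of them. Now $\|E\|_\kappa=\kappa\prod_{\pi'\neq\pi}\max(\kappa,|\pi-\pi'|)$ and $|E'(\pi)|=p^{-\fd}$, so Lemma \ref{lem:roots} gives
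\begin{equation}\label{eq:E}
\kappa\,p^{-\fd}\leq\|E\|_\kappa\leq p^{2M-\fd}\leq p^{-m-1}.
\end{equation}
On the other hand, $\|E\|_\kappa\to1/p$ as $\kappa\to|\pi|$. By continuity there are radii $\kappa'<\kappa<|\pi|$ in $p^\Q$ with
\[
\|F-F(\pi)\|_\kappa=\rho,\qquad\|F-F(\pi)\|_{\kappa'}=\rho/p.
\]
Since $F$ is integral, $\kappa'\geq\rho/p$.

Choose $w\in C$ in the disc of radius $\kappa'$, and put $\tau=E(w)/p^m$. If we avoid finitely many residue classes of this disc, both $F-F(\pi)$ and $E$ attain their norms at $w$. By \eqref{eq:E},
\begin{equation}\label{eq:w}
|F(w)-F(\pi)|=\rho/p,\qquad 1\leq v(\tau)\leq O(1),
\end{equation}
with a constant independent of $n$.

We impose one more condition. Represent each element of $\Sigma$ by a sequence in $C$, and let $\beta$ be the $n$-th term. If $|\beta|=|\tau|$, choose $q\geq1$ with $qv(\beta)\in\Z$ and require
\begin{equation}\label{eq:avoid}
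(\tau/\beta)^q\not\equiv1\pmod{\mathfrak m_C}.
\end{equation}
This also excludes only finitely many residue classes, since $E$ has a zero in the disc.

The field $C^\flat$ is the completed algebraic closure of $k((\pi^\flat))$, and $|w|=|\pi|$. So there is an isometric $k$-endomorphism $\gamma$ of $C^\flat$ with $\gamma(\pi^\flat)=w^\flat$. Extend $\theta\circ W(\gamma)$ to an $\cO_L$-linear homomorphism
\[
\vartheta\colon A_L:=A\otimes_{\cO_{L_0}}\cO_L\to\cO_C,\qquad\vartheta([\pi^\flat])=w.
\]
We claim that
\begin{equation}\label{eq:far}
|\tau-\vartheta(s(\beta))|\geq|\tau|.
\end{equation}
This is clear if $|\beta|\neq|\tau|$. Otherwise, $s(\beta)^q$ is the product of a power of $p$, a power of $[\pi^\flat]$ and a Teichm\"uller unit. Since $w/\pi\equiv1$, we get $(\vartheta(s(\beta))/\beta)^q\equiv1$, and \eqref{eq:avoid} proves the claim.

The kernel of $\theta$ on $A_L\subset B^+$ is generated by $[\pi^\flat]-\pi$. Choose $b\in\cO_C^\flat$ of absolute value $\kappa$, put $S=([\pi^\flat]-\pi)/[b]$, and let $\cA\subset B^+$ be the ring of sums $\sum_ja_jS^j$ with $a_j\in A_L$. Since $|w-\pi|<\kappa$, formula \eqref{eq:tel} shows that $\vartheta$ extends term by term to a homomorphism $\cA\to\cO_C$. It commutes with $S$-adically convergent sums.

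\begin{lemma}\label{lem:ring}
We have $\lambda\in S\cA$, hence $A_m\subset\cA$, and $\vartheta(\lambda)=\tau$. The entries of $u=T(x)-[T^\flat]$ lie in $p^cS\cA$, and $|\vartheta(u)|=\rho/p$.
\end{lemma}

\begin{proof}
The element $\pi/[\pi^\flat]=1-[b/\pi^\flat]S$ is a unit of $\cA$. So every non-zero element of $\cO_L$, including $p$, is a unit of $\cA$ times a Teichm\"uller element of the same absolute value.

Let $f\in\cO_L[Z]$ satisfy $f(\pi)=0$ and $\|f\|_\kappa\leq p^{-l}$. Expanding $f([\pi^\flat])=\sum_{j\geq1}f_j[b]^jS^j$, we conclude that $f([\pi^\flat])\in p^lS\cA$. Apply this to $E$ and to the entries of $F-F(\pi)$. Since $u\equiv F(\pi)-F([\pi^\flat])$ modulo $\xi A=p^m\lambda A$, the lemma follows from \eqref{eq:E} and \eqref{eq:w}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Proposition \ref{prop:conv} and Lemma \ref{lem:ring}, the vector $y_n=y(u_n)$ has entries in $\cA_n$. The vector $G_n'y_n$ represents $\per(x_n)$, which lies on $Z(\fh_{x_n})$. By Lemma \ref{lem:symbol}(2), for every $l$ and almost all $n$,
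\[
(p\xi)^{2hD}P_{n,I}(y_n)=(P_{n,I}\circ G_n)(G_n'y_n)\in p^{lm_n}\cA_n.
\]
Since $v(\vartheta_n(\xi))=m_n+O(1)$, it follows that $\vartheta_n(P_{n,I}(y_n))\to0$.

We now compute this limit in a second way. Since $\vartheta_n(\xi)\to0$, the rule
\[
\alpha\bigl(\lim\theta(a_n)\bigr)=\lim\vartheta_n(a_n)\qquad(a_n\in A)
\]
defines a ring endomorphism of $\cO_\Omega$. It extends to an isometric embedding $\alpha\colon\Omega\to\Omega$. The same formula holds for $a_n\in A_{m_0}$.

Put $\tau_\infty=\lim\tau_n$ and $u_\infty=\lim\vartheta_n(u_n)$. The series involved converge uniformly in $n$, because $|\tau_n|\leq1/p$ and $|\vartheta_n(u_n)|\leq p^{-c-1}$. Applying $\alpha$ to coefficients, we obtain
\[
P_I^\alpha\bigl(\tau_\infty;\,y_{x_\infty}^\alpha(u_\infty)\bigr)=0\quad\text{for every }I.
\]
By \eqref{eq:w} and \eqref{eq:far}, $\tau_\infty\notin\alpha(\Sigma)$. So $y^\alpha_{x_\infty}(u_\infty)$ lies on $W^\alpha$. As $|u_\infty|=\rho/p$, this contradicts Lemma \ref{lem:isolated}(1) for the extension $\alpha$.
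\end{proof}

\section{\bf Limits of points with bounded different}\label{sec:limits}

By Theorem \ref{thm:main}(1) and Lemma \ref{lem:hensel}, all the rings $\cO_{L_n}$ lie in one ring $A_m$. By \eqref{eq:tel}, the map $\prod_nA\to W(\cO_\Omega^\flat)$ extends to a homomorphism $\prod_nA_m\to B^+(\Omega)$. So the canonical lifts of the $x_n$ converge to a lift $\hat x$ of $x_\infty$.

After enlarging $m$, the vectors $G'_ny(u_n)$ have entries in $A_m$, and they converge to a vector representing $\per(\hat x)$. For each $I$, some primitive form of degree $D$ over $\Z_p$ in the variables $I$ vanishes at $\per(x_n)$. These forms have non-zero limits over $\Z_p$. Hence $\per(\hat x)$ lies on a $\Q_p$-variety $Z$ of dimension less than $\Delta$.

Let $M_0\subset\Omega$ be the closed subfield generated by $C$ and $x_\infty$. Let $\Omega_0\subset\Omega$ be its completed algebraic closure and $\Gamma$ its Galois group. The limit of the $\tilde x_n$ is defined over $\Omega_0$. Specializing there, we regard $g$ and $y(\uu)$ as having coefficients in $B^+(\Omega_0)[1/\xi]$. Choose a coefficient field, so that $B^+(\Omega_0)=\Omega_0[[\xi]]$ as abstract $\Q_p$-algebras.

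\begin{lemma}\label{lem:rigid}
Let $\Omega_1\supset\Omega_0$ be any field and let $u\in\xi\Omega_1[[\xi]]^d$. If $[g^{-1}y(u)]$ lies on an $\Omega_1$-variety $Z_1$ of dimension less than $\Delta$, then $u\in\Omega_0[[\xi]]^d$.
\end{lemma}

\begin{proof}
Suppose that a coefficient $b$ of $u$ is not in $\Omega_0$. Extend it to a transcendence basis of $\Omega_1/\Omega_0$. Send $b$ to $b+z$ and fix the rest of the basis. By Hensel's lemma this extends to an $\Omega_0$-algebra map $\epsilon\colon\Omega_1\to\Omega_1[[z]]$, whose image is algebraic over $\Omega_1(z)$.

Put $\F=\Omega_1((\xi))$. Taylor expansion from $\iota$, evaluated at $\uu=\epsilon(u)$, defines a non-constant arc $a$ over $\F$, with period $[y(\epsilon(u))]$. This period lies on $g\cdot\epsilon(Z_1)$, which is defined over an algebraic extension of $\F(z)$. So $\delta(a)\leq\dim Z_1+1\leq\Delta$, a contradiction.
\end{proof}

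\begin{prop}\label{prop:orbit}
The lift $\hat x$ has values in $B^+(\Omega_0)$, and its $\Gamma$-orbit modulo $\xi^2$ is finite.
\end{prop}

\begin{proof}
Extend the coefficient field to one of $B^+(\Omega)$. Lemma \ref{lem:rigid} with $\Omega_1=\Omega$ gives the first assertion, since a lift is determined by its coordinates $T_i$.

Suppose that the lifts $\sigma_j\hat x$, for $\sigma_j\in\Gamma$ and $j\in\mathbb N$, are pairwise distinct modulo $\xi^2$. By functoriality, $\per(\sigma_j\hat x)$ lies on $h_jZ$ for some $h_j\in\GL_r(\Z_p)$. Let $\Omega_1$ be the ultrapower of the abstract field $\Omega_0$. The $u(\sigma_j\hat x)$ define, coefficient by coefficient, an element $u\in\xi\Omega_1[[\xi]]^d$ whose first coefficient is not in $\Omega_0^d$. The $h_j$ define $h_\infty\in\GL_r(\Omega_1)$. Modulo each power of $\xi$, the equations of $h_jZ$ give polynomial identities in finitely many coefficients. Hence $[g^{-1}y(u)]\in h_\infty Z$, contradicting Lemma \ref{lem:rigid}.
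\end{proof}

\begin{lemma}\label{lem:gauss}
Let $C'\supset C$ be complete and algebraically closed, and let $M'$ be the completion of $C'(S_1,\dots,S_d)$ for the Gauss norm. Then $S_1$ has no lift to $B^+(\widehat{\overline{M'}})/\xi^2$ with finite Galois orbit.
\end{lemma}

\begin{proof}
Averaging would give an invariant lift $[S_1^\flat](1+bt)$. Then $\sigma\mapsto b-\sigma(b)$ is the Kummer character of $S_1$, which is surjective onto $\Z_p$. By the Ax--Sen--Tate theorem, $b$ lies in the completion of $M'(S_1^{1/p^\infty})$. This field has the orthonormal basis $S_1^q$, for $q\in\Z[1/p]\cap[0,1)$, consisting of Galois eigenvectors. So the coefficient of $S_1^0$ in $b-\sigma(b)$ is zero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
Suppose that the reductions have a closure of dimension $d$. On a suitable affine open subset of the model, lift a Noether normalization of the special fibre to functions $S_1,\dots,S_d$. Since $k$ is countable, we can choose integral unlikely points $x_n$, all in one chart, such that the reductions of $(S_i(x_n))_i$ eventually leave every hypersurface of $\mathbb A^d_k$.

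Then $C(S_1(x_\infty),\dots,S_d(x_\infty))$ carries the Gauss norm, and $M_0$ is finite over its completion. By Proposition \ref{prop:orbit}, the element $\hat x(S_1)$ contradicts Lemma \ref{lem:gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Suppose that the degrees of the $x_n$ tend to infinity. By Proposition \ref{prop:few}(2), $x_\infty\notin U(C)$. Since $T$ is \'etale, $a=T(x_\infty)$ is not in $C$.

Choose $b\in C^\times$ with $|b|$ smaller than the distance from $a$ to $C$. Take $C'=\Omega$ and $d=1$ in Lemma \ref{lem:gauss}. For $z\in C$ we have $|a+bS_1-z|=|a-z|$. So $a\mapsto a+bS_1$ defines an isometric $C$-embedding of $C(a)$ in $M'$. Extend it to an embedding of $\Omega_0$ in $\widehat{\overline{M'}}$.

An open subgroup of the Galois group of $M'$ acts on the image through $\Gamma$. By Proposition \ref{prop:orbit}, the image of $\hat x(T)$ is a lift of $a+bS_1$ with finite orbit modulo $\xi^2$. The constants $a,b\in C'$ have invariant lifts in $B^+(C')$. So $S_1$ has a lift with finite orbit, contradicting Lemma \ref{lem:gauss}.
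\end{proof}

\section{\bf The proofs of the main theorems}\label{sec:applications}

It remains to compute $\Delta$. An arc descends to a countable field, which we may embed in $\C$. This does not change $\delta(a)$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
On a curve, a non-constant arc is injective on the completed local ring at its centre. So $\delta(a)$ is the dimension of the Zariski closure of the formal period map at that point. By analytic continuation over $\C$, this dimension is $N$. Hence $\Delta=N-1$. Now apply Theorem \ref{thm:main}(2), and recall that $\Q_p$ has finitely many extensions of each degree.
\end{proof}

\begin{prop}\label{prop:Delta}
If $\V$ is simple, then $\Delta\geq N-d$ on a dense Zariski open subset $X^\circ\subset X$.
\end{prop}

\begin{proof}
We work over $\C\supset K_0$. For an irreducible subvariety $X'$, the Zariski closure of its local period image is an orbit $\check D'$ of its connected algebraic monodromy group. Let $N(X')=\dim\check D'$. These orbits have degree at most a constant $c_0$, since each is the closure of $\exp(\mathfrak n)\cdot\Fil$ for a linear space $\mathfrak n$ of nilpotent matrices.

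The Ax--Schanuel theorem \cite{BT} says the following. If an algebraic subvariety of $X'\times\check D'$ meets the graph of the period map in a component of larger than expected dimension, then that component projects into a proper subvariety of $X'$. Apply it, on a resolution of $X'$, to the Zariski closure of $(a,\per(a))$, where $a$ is a non-constant arc with Zariski closure $X'$. This gives
\begin{equation}\label{eq:AS}
\delta(a)\geq N(X')-\dim X'+1.
\end{equation}

Let $\Xi$ be the set of centres of non-constant arcs whose period lies on a variety of dimension at most $N-d$ and degree at most $c_0$. For a given family of such varieties, the existence of an arc is a closed condition: the pulled-back ideal must have colength at least $q$ modulo the $q$-th power of the maximal ideal, for all $q$. So $\Xi$ is constructible and defined over $K_0$.

Suppose that $\delta(a)\leq N-d$. Cut $\check D'$ by $\dim X'-1$ general hyperplanes through the period of a smooth point of $X'$. By \eqref{eq:AS}, this shows that the point lies in $\Xi$. So $X'\subset\overline\Xi$, and it suffices to prove that $\Xi$ is not dense.

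If it were dense, it would contain a Hodge generic point at which the period map is immersive. The closure $X'$ of an arc through this point as above satisfies $N(X')<N$, by \eqref{eq:AS}. Its connected monodromy group is therefore a proper subgroup of that of $X$. It is normal by \cite{And}, since $X'$ is Hodge generic, and so it is trivial. Thus the period map is constant on $X'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Apply Theorem \ref{thm:main} to $X^\circ$. For (2), use the model obtained by removing from $\mathcal X$ the closure of $X\setminus X^\circ$. The special fibre of this closure has dimension less than $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Take the $p$-adic local system attached to the adjoint representation. It is de Rham \cite{LZ}, and its filtered connection is the automorphic one \cite{DLLZ}. The hypothesis on $X$ gives $N=\dim S$.

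Suppose that $x$ lies on a special subvariety $S'$, attached to a subgroup of the adjoint group with Lie algebra $\mathfrak g'$. Then $\fh_x\subset\mathfrak g'_{\Q_p}$. The proof of Lemma \ref{lem:Z} gives $\delta(x)\leq\dim D_\dR(\mathfrak g'_{\Q_p})/\Fil^0=\dim S'$. Now apply Theorem \ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Take $\V=T_p(A)$, so that $N=g(g+1)/2$. As observed by Lam and Petrov in the appendix to \cite{IMZ}, the kernel of $\varphi_{A_x}$ has all Hodge--Tate weights zero. By Sen's theorem it is fixed by an open subgroup of inertia. A vector in the kernel therefore lies in $\Fil^0V_x\otimes B_\dR$.

If the kernel is non-zero, $\per(x)$ lies on the $\Q_p$-variety of Lagrangians containing a given non-zero vector. So $\delta(x)\leq g(g-1)/2=N-g\leq N-2$, and Theorem \ref{thm:A} applies.
\end{proof}

\end{document}
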